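# Every collision of Zakharov–Kuznetsov solitons is inelastic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Zakharov–Kuznetsov equation in dimensions 2 and 3 and the modified Zakharov–Kuznetsov equation in dimension 2. We prove that a solution which is a pure $N$-soliton as $t\to-\infty$, with $N\ge2$, is never a pure multi-soliton as $t\to+\infty$. There is no restriction on $N$, on the distinct speeds, on the positions or on the signs. The reason is that these multi-solitons, although built from exponentially localized waves, never decay exponentially in space. We also find their exact exponential rate of convergence in time. The proof uses no small parameter and no numerical input.

## 1. Introduction

Write $\mathbf x=(x,y)\in\mathbb R\times\mathbb R^{d-1}$ and consider

$$\partial_tu+\partial_x(\Delta u+u^p)=0,\qquad (d,p)\in\{(2,2),(3,2),(2,3)\}.\tag{ZK}$$

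For $c>0$, let $Q_c$ be the positive radial $H^1$ solution of $-\Delta Q_c+cQ_c=Q_c^p$. Fix speeds $0<c_1<\dots<c_N$, positions $\mathbf x_j\in\mathbb R^d$ and signs $\sigma_j$, with $\sigma_j=1$ if $p=2$ and $\sigma_j=\pm1$ if $p=3$. Set

$$R_j(t,\mathbf x)=\sigma_jQ_{c_j}(\mathbf x-c_jt\,\mathbf e_1-\mathbf x_j),\qquad R=\sum_{j=1}^NR_j .$$

Valet [21] proved that there is a unique solution $U$ with $\|U(t)-R(t)\|_{H^1}\to0$ as $t\to+\infty$. We call it the *outgoing $N$-soliton*. He also proved that there are $t_0,\delta_0>0$ such that, for every $s$, $U\in C([t_0,\infty);H^s)$ and

$$\|U(t)-R(t)\|_{H^s}\le C_se^{-\delta_0t}\qquad(t\ge t_0).\tag{1.1}$$

The symmetry $u(t,x,y)\mapsto u(-t,-x,y)$ gives the *incoming $N$-solitons*, which have the same behavior as $t\to-\infty$.

The collision problem, raised in the introduction of [21], asks what these solutions do in the other time direction. The collision is *elastic* if an incoming multi-soliton is also an outgoing one, possibly with different parameters. For $d=1$ and $p=2,3$ the equation is integrable and all collisions are elastic.

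### Previous results

For (ZK), inelasticity has been observed numerically [8, 10]. The best rigorous result on collisions is due to Pilod and Valet [20]. For $p=2$, they describe for all time the collision of two solitons with nearly equal speeds and small transverse offset. They obtain an upper bound for the defect, but do not show that it is nonzero. To my knowledge, inelasticity has not been proved for any collision in (ZK).

For the quartic generalized KdV equation, Martel and Merle proved inelasticity for two solitons of very different speeds [13] or nearly equal speeds [14]. In [15] they treated $N$ solitons under the condition $\sum_j(1-c_j/c_N)^2<1/16$. They conjectured there that no condition is needed, and they expect the same for general nonintegrable systems. Perturbative results for other one-dimensional models include [17, 18, 19]. For the five-dimensional critical wave equation, whose solitons decay algebraically, see [16].

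### New results

**Theorem 1.** *Let $u$ be any incoming $N$-soliton of (ZK), with $N\ge2$. Then $u$ is not an outgoing multi-soliton.*

*More precisely, suppose that $u$ is global and bounded in $H^1$, which is automatic when $p=2$. Then, for every $\beta>0$,*

$$\limsup_{t\to+\infty}\int_{x<\beta t}u(t,\mathbf x)^2\,d\mathbf x>0.\tag{1.2}$$

In particular, $u$ cannot approach any finite sum of localized waves moving to the right at positive speeds. This includes sums with equal speeds, logarithmic corrections to the trajectories, or excited states. In the terminology of [5], $u$ is never non-dispersive. I know of no earlier inelasticity theorem for exponentially localized solitons that covers all values of the parameters.

Theorem 1 follows from a description of the tail of $U$. Define

$$\lambda_*=\min_{2\le j\le N}\sqrt{c_{j-1}}\,(c_j-c_{j-1}).$$

**Theorem 2.** *Let $U$ be any outgoing $N$-soliton, with $N\ge2$.*

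1. *For all $s\geq 0$ and $r<\lambda_*$, we have $\|U(t)-R(t)\|_{H^s}\le C_{s,r}e^{-rt}$ for $t\ge t_0$.*
2. *For every $A\in\mathbb R$,*
$$\limsup_{t\to+\infty}\frac1t\log\|U(t)-R(t)\|_{L^2(x>At)}=-\lambda_* .$$
3. *For every $\gamma>0$ and every $t$ in the interval of existence,*
$$\int e^{\gamma x}\,U(t,\mathbf x)^2\,d\mathbf x=+\infty .$$

Côte and Friederich [1] conjectured that multi-solitons of the generalized KdV and nonlinear Schrödinger equations decay exponentially in space. Part 3 shows that the analogous statement is false for every multi-soliton of (ZK). It also shows that compactly supported data, and data equal to a finite sum of solitons, never evolve into a pure $N$-soliton with $N\ge2$.

In Section 8 we use Theorem 1 to complete the description in [20]: the defect has positive limiting mass, and both speeds change strictly.

The results are qualitative in two respects. They give no explicit lower bound in (1.2). They also do not describe the mass left behind; for $p=2$, they do not exclude that it forms an infinite train of ever smaller solitons.

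### Idea of the proof

The outer strategy is that of Martel and Merle [15]. Purity in one time direction forces exponential decay on one side in space, and one contradicts this by computing a tail in the other time direction. In one dimension the tail is itself exponential. One must then compare two exponents and prove that one particular coefficient is nonzero, and both tasks restrict the speeds. The transverse variable removes these restrictions in three ways.

* A localized source of size $e^{-\lambda t}$ moving at speed $c$ creates tails $e^{-kx+i\eta\cdot y}$, where $k(c+|\eta|^2-k^2)=\lambda$. Since $k\to0$ as $|\eta|\to\infty$, exponential decay at any rate forces the amplitude to vanish for large $\eta$. By analyticity it then vanishes identically.
* Different solitons emit along different curves in the $(k,\eta)$ variables. This prevents cancellation between them.
* The tail of a soliton is a continuous superposition of exponentials. The amplitude therefore vanishes for a whole analytic family of incident waves. We continue this identity to a point where the amplitude is the sum of a bounded term and a divergent positive integral.

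## 2. Preliminaries

Besides (1.1), we use the following known facts.

**Ground states** [6]. For every multi-index $\alpha$,

$$|\partial^\alpha Q_c(\mathbf x)|\le C_\alpha e^{-\sqrt c|\mathbf x|},\qquad Q_c(\mathbf x)\ge C^{-1}\langle\mathbf x\rangle^{-\frac{d-1}2}e^{-\sqrt c|\mathbf x|}.\tag{2.1}$$

**The linearized operator** [11, 22]. The operator $L=-\Delta+c-pQ_c^{p-1}$ has essential spectrum $[c,\infty)$. Its kernel is spanned by $\partial_1Q_c,\dots,\partial_dQ_c$, and $L\partial_cQ_c=-Q_c$. Since $p\le1+4/d$, we have $\langle Lh,h\rangle\ge0$ for all $h\in H^1$ orthogonal to $Q_c$ in $L^2$.

**The Cauchy problem** [4, 7, 12]. The equation is locally well posed in $H^1$. Higher Sobolev regularity persists, and mass and energy are conserved. For $p=2$, solutions are global and bounded in $H^1$.

### Notation

Constants may depend on all the soliton parameters. We write $\|\cdot\|$ for the $L^2$ norm and set

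$$\gamma_0=\tfrac14\min\Big(\sqrt{c_1},\ \min_{j\ge2}(\sqrt{c_j}-\sqrt{c_{j-1}})\Big),\qquad J=\{j\ge2:\sqrt{c_{j-1}}(c_j-c_{j-1})=\lambda_*\}.$$

Define

$$V_j=pQ_{c_j}^{p-1}(\cdot-\mathbf x_j),\qquad L_j=-\Delta+c_j-V_j,\qquad W_j(t)=V_j(\cdot-c_jt\,\mathbf e_1)=pR_j^{p-1}(t).$$

All derivatives of $V_j$ are $O(e^{-\sqrt{c_j}|\mathbf x|})$, hence $O(e^{-4\gamma_0|\mathbf x|})$.

For $F:[t_0,\infty)\to L^2$, define its *rate* by

$$\rho(F)=\liminf_{t\to\infty}\Big(-\frac1t\log\|F(t)\|\Big).$$

We use the same definition for scalar functions. Call $F$ *regular* if it is continuous and bounded with values in $H^s$ for every $s$. By interpolation, a regular $F$ satisfies $\|F(t)\|_{H^s}\le C_{s,r}e^{-rt}$ for all $s$ and all $r<\rho(F)$. Hence, for regular $F$ and $G$,

$$\rho(\partial^\alpha F)\ge\rho(F),\qquad \rho(FG)\ge\rho(F)+\rho(G).$$

We write

$$F\approx G\quad\text{if}\quad\rho(F-G)>\lambda_* .$$

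## 3. Reduction to a linear equation

**Lemma 3.** *Let $w,g$ be regular, with $\partial_tw=\partial_xL_jw+g$ and $\rho(w)>0$. Then $\rho(w)\ge\rho(g)$.*

*Proof.* We may assume that $w,g$ are real and $\mathbf x_j=0$. Write $L=L_j$ and $Q=Q_{c_j}$.

The compression of $L$ to $Q^\perp$ is nonnegative and has essential spectrum in $[c_j,\infty)$. Its kernel is

$$\mathcal K=Q^\perp\cap\operatorname{span}\{\partial_1Q,\dots,\partial_dQ,\partial_cQ\}.$$

Thus $\|h\|^2\le C\langle Lh,h\rangle$ for $h$ orthogonal to $Q$ and $\mathcal K$. Also $L\mathcal K\subset\mathbb RQ$, so $D=\partial_xL|_{\mathcal K}$ maps $\mathcal K$ to itself and $D^2=0$.

Suppose that $r=\rho(w)<\rho(g)$. Decompose $w=aQ+n+h$ orthogonally, with $n\in\mathcal K$ and $h\perp Q,\mathcal K$. We have

$$\frac d{dt}\langle w,Q\rangle=\langle g,Q\rangle,\qquad\frac d{dt}\langle Lw,w\rangle=2\langle Lw,g\rangle.$$

Integration from $+\infty$ gives $\rho(a)>r$ and $\rho(\langle Lw,w\rangle)>2r$. Since

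$$\langle Lh,h\rangle=\langle L(n+h),n+h\rangle=\langle Lw,w\rangle+O(|a|\,\|w\|),$$

we get $\rho(h)>r$.

Projecting the equation on $\mathcal K$ gives $n'=Dn+e$ with $\rho(e)>r$. As $\rho(n)>0$,

$$n(t)=-\int_t^\infty\big(1+(t-s)D\big)e(s)\,ds .$$

So $\rho(n)>r$. Hence $\rho(w)>r$, a contradiction. ∎

Let

$$\mathcal Lz=\partial_tz+\partial_x\Big(\Delta z+\sum_jW_jz\Big).$$

**Proposition 4.** *If $z$ and $\mathcal Lz$ are regular and $\rho(z)>0$, then $\rho(z)\ge\rho(\mathcal Lz)$.*

*Proof.* Suppose that $r=\rho(z)<\rho(\mathcal Lz)$. Let $S(t)=e^{-t\partial_x\Delta}$. Duhamel's formula from $+\infty$ gives $z=z_0+z_1+\dots+z_N$, where

$$z_0(t)=-\int_t^\infty S(t-s)\mathcal Lz(s)\,ds,\qquad z_j(t)=\int_t^\infty S(t-s)\partial_x(W_jz)(s)\,ds.$$

These functions are regular, with $\rho(z_0)>r$ and $\rho(z_j)\ge r$. For $j\ge1$,

$$\partial_tz_j+\partial_x(\Delta z_j+W_jz_j)=-\partial_x\Big(W_j\sum_{0\le i\le N,\ i\ne j}z_i\Big).\tag{3.1}$$

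For $s\ge0$, the operator $e^{-\gamma_0x}S(-s)e^{\gamma_0x}$ is a Fourier multiplier whose symbol has modulus

$$e^{-s\gamma_0(3\xi^2+|\eta|^2-\gamma_0^2)}\le e^{\gamma_0^3s}.$$

Therefore, for $i\ge1$,

$$\|e^{-\gamma_0(x-c_it)}z_i(t)\|\le C\int_t^\infty e^{-\gamma_0(c_i-\gamma_0^2)(s-t)}\|z(s)\|_{H^1}\,ds,$$

and the right side has rate at least $r$. For $i>j$ we have

$$|W_j|\le Ce^{-\gamma_0(c_i-c_j)t}\,e^{-\gamma_0(x-c_it)}.\tag{3.2}$$

So $\rho(W_jz_i)>r$ whenever $i>j$.

Now assume that $\rho(z_i)>r$ for $0\le i<j$. Then the right side of (3.1) has rate greater than $r$. Lemma 3, applied in the frame moving at speed $c_j$, gives $\rho(z_j)>r$. By induction $\rho(z)>r$, a contradiction. ∎

**Proposition 5.** *The error $v=U-R$ satisfies $\rho(v)\ge\lambda_*$ and*

$$\mathcal Lv\approx-\partial_x\sum_{j\in J}W_jR_{j-1}.\tag{3.3}$$

*Proof.* Let $i<j$ and $m\ge1$. For $0\le\theta\le m\sqrt{c_i}$ we have $|R_i|^m\le Ce^{-\theta(x-c_it)}$. For $0\le\theta<\sqrt{c_j}$, the function $e^{-\theta(x-c_jt)}R_j$ is bounded in $L^2$. Hence

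$$\rho(R_i^mR_j)\ge\min(m\sqrt{c_i},\sqrt{c_j})\,(c_j-c_i).$$

The right side is at least $\lambda_*$. It is strictly larger unless $m=1$, $i=j-1$ and $j\in J$. A product of three different solitons contains a nonadjacent pair. It follows that

$$R^p-\sum_jR_j^p\approx\sum_{j\in J}W_jR_{j-1},$$

and both sides have rate at least $\lambda_*$.

Next, $\mathcal Lv=-\partial_x\big(R^p-\sum_jR_j^p+E\big)$, where

$$E=\big[(R+v)^p-R^p-pR^{p-1}v\big]+\Big[pR^{p-1}-\sum_jW_j\Big]v.$$

We have $\rho(E)\ge\min(2\rho(v),\lambda_*+\rho(v))$. By (1.1), $v$ is regular and $\rho(v)>0$. Proposition 4 gives $\rho(v)\ge\min(\lambda_*,2\rho(v))$, which forces $\rho(v)\ge\lambda_*$. Then $\rho(E)\ge2\lambda_*$, and (3.3) follows. ∎

This proves part 1 of Theorem 2.

## 4. The stationary problem

### 4.1. The resolvent

For $\operatorname{Re}\lambda>0$, let $M_{j,\lambda}$ be the Fourier multiplier with symbol

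$$\frac{i\xi}{\lambda+i\xi(c_j+\xi^2+|\eta|^2)} .$$

**Lemma 6.** *For every $\lambda>0$ and every integer $s\ge0$, the operator*

$$G_{j,\lambda}=(1-M_{j,\lambda}V_j)^{-1}M_{j,\lambda}$$

*is well defined and bounded on $H^s$. It depends real-analytically on $\lambda\in(0,\infty)$. The function $\Phi=G_{j,\lambda}g$ satisfies*

$$(\lambda+\partial_xL_j)\Phi=\partial_xg,\qquad\Phi=M_{j,\lambda}(g+V_j\Phi).\tag{4.1}$$

*Proof.* For real $\theta$ we have $|\theta|\le(1+|\lambda|/\operatorname{Re}\lambda)\,|\lambda+i\theta|$. So $M_{j,\lambda}$ gains two derivatives, locally uniformly in $\lambda$, and is holomorphic in $\lambda$. Since $V_j$ is a Schwartz function, $M_{j,\lambda}V_j$ is compact on $H^s$.

Suppose that $\Phi=M_{j,\lambda}V_j\Phi$ with $\lambda>0$. Then $\Phi\in H^\infty$, and $w=e^{-\lambda t}\Phi$ solves $\partial_tw=\partial_xL_jw$. Lemma 3 gives $\rho(w)=\infty$, so $\Phi=0$.

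The Fredholm alternative now gives invertibility, and inversion preserves analyticity. The identities (4.1) follow from the definitions. ∎

### 4.2. The far field

Set

$$\ell_c(k,\eta)=k(c+|\eta|^2-k^2),\qquad I=[\lambda_*,2\lambda_*],\qquad\Omega=\{\eta\in\mathbb R^{d-1}:|\eta|>\eta_0\},$$

where $\eta_0>0$ is defined by $\gamma_0\eta_0^2=3\lambda_*$.

Let $c\ge c_1$. Then $\partial_k\ell_c\ge c_1/2$ for $0\le k\le\gamma_0$, and $\ell_c(\gamma_0,\eta)>3\lambda_*$ for $\eta\in\Omega$. So, for $0<\lambda<3\lambda_*$ and $\eta\in\Omega$, the equation $\ell_{c_j}(k,\eta)=\lambda$ has a unique root $k=k_j(\lambda,\eta)$ in $(0,\gamma_0)$. This root is real-analytic in $(\lambda,\eta)$, and

$$0<k_j(\lambda,\eta)\le\lambda/|\eta|^2,\qquad 0<\partial_\lambda k_j\le2/c_1.\tag{4.2}$$

For integers $s\geq 0$, let $Y^s$ be the space with norm $\|e^{2\gamma_0\langle\mathbf x\rangle}f\|_{H^s}$. For $f\in Y^0$, define

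$$\widetilde f(k,\eta)=\int f(\mathbf x)\,e^{kx-i\eta\cdot y}\,d\mathbf x.$$

This function is holomorphic where $|\operatorname{Re}k|^2+|\operatorname{Im}\eta|^2<4\gamma_0^2$. For real $\eta$ and $|\operatorname{Re}k|\le\gamma_0$, integration by parts gives

$$|\widetilde f(k,\eta)|\le C_s\langle\eta\rangle^{-s}\|f\|_{Y^s}.\tag{4.3}$$

Finally, let

$$\gamma_1=\frac{\lambda_*}{2(c_N+\eta_0^2)}<\gamma_0,\qquad\chi(x)=\min(e^{\gamma_0x},e^{\gamma_1x}).$$

**Lemma 7.** *For $\lambda\in I$ and $f\in Y^d$, define*

$$M^{\rm far}_{j,\lambda}f(\mathbf x)=-(2\pi)^{1-d}\int_\Omega k\,\widetilde f(k,\eta)\,e^{-kx+i\eta\cdot y}\,\partial_\lambda k\,d\eta,\qquad k=k_j(\lambda,\eta).$$

*Then, uniformly for $\lambda\in I$,*

$$\|e^{-\gamma_0x}M_{j,\lambda}f\|+\|\chi\,(M_{j,\lambda}f-M^{\rm far}_{j,\lambda}f)\|\le C\|f\|_{Y^0}.$$

*Proof.* Put $P(k)=\lambda-\ell_{c_j}(k,\eta)$. The Fourier transform in $y$ of $M_{j,\lambda}f$ is

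$$\frac1{2\pi i}\int_{\operatorname{Re}k=0}e^{-kx}\,\frac{-k}{P(k)}\,\widetilde f(k,\eta)\,dk,$$

with the line oriented upward. For $k=\gamma+i\nu$ with $|\gamma|\le\gamma_0$,

$$\operatorname{Re}P(k)=P(\gamma)-3\gamma\nu^2,\qquad\operatorname{Im}P(k)=-\nu(c_j+|\eta|^2-3\gamma^2+\nu^2).$$

Since $c_j\ge16\gamma_0^2$, we have $|\operatorname{Im}P(k)|\ge\max(13\gamma_0^2|\nu|,\,3\gamma_0\nu^2)$. So all zeros of $P$ in this strip are real. Moreover $|P(\gamma)|\le2|P(k)|$, and therefore

$$|k/P(k)|\le C+2\gamma_0/|P(\gamma)|.\tag{4.4}$$

For fixed $x$ and $\eta$ the integrand is $O(\nu^{-2})$, so the contour can be shifted within the strip. Consider a set of $\eta$ on which $|P(\gamma)|\ge\lambda_*/2$. By (4.4) and Plancherel's theorem, the integral over $\operatorname{Re}k=\gamma$, restricted to that set, defines a function $F$ with $\|e^{\gamma x}F\|\le C\|e^{\gamma x}f\|$. We use this three times.

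* For all $\eta$, we have $P\ge\lambda_*$ on $[-\gamma_0,0]$. Shifting to $-\gamma_0$ gives the first estimate.
* For $\eta\notin\Omega$, we have $P\ge\lambda_*/2$ on $[0,\gamma_1]$. We shift to $\gamma_1$ and meet no pole.
* For $\eta\in\Omega$, we have $P(\gamma_0)\le-\lambda_*$. We shift to $\gamma_0$ and cross only the simple pole $k=k_j(\lambda,\eta)$. Since $P'(k)=-1/\partial_\lambda k$, it contributes $-k\widetilde f(k,\eta)e^{-kx}\partial_\lambda k$.

The last two shifts give the second estimate. ∎

### 4.3. The tail of a soliton

For $a\in\{c_1,\dots,c_{N-1}\}$, define

$$\psi_{a,\kappa}(\mathbf x)=e^{-\kappa x}\int_{\mathbb S^{d-2}}\cosh\big(\sqrt{a-\kappa^2}\;\omega\cdot y\big)\,d\omega,$$

where $d\omega$ is the uniform probability measure and $\mathbb S^0=\{\pm1\}$. This is an entire function of $\kappa$.

**Lemma 8.** *Let $\kappa_1=\sqrt a+\gamma_0$. There is $\mu_a\in L^1(\sqrt a,\kappa_1)$, positive on an interval $(\sqrt a,\sqrt a+\varepsilon)$, such that*

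$$\Big|Q_a(\mathbf x)-\int_{\sqrt a}^{\kappa_1}\mu_a(\kappa)\,\psi_{a,\kappa}(\mathbf x)\,d\kappa\Big|\le Ce^{-\kappa_1x}\qquad\text{on }\mathbb R^d .$$

*Proof.* Let $h=Q_a^p$, let hats denote the Fourier transform in $y$, and put $\kappa=\sqrt{a+|\theta|^2}$. The equation for $Q_a$ gives

$$\widehat Q_a(x,\theta)=\frac1{2\kappa}\int e^{-\kappa|x-x'|}\,\widehat h(x',\theta)\,dx'.$$

By (2.1), $|\widehat h(x',\theta)|\le C\langle\theta\rangle^{-d}e^{-\frac32\sqrt a|x'|}$. Note also that $\kappa_1\le\frac54\sqrt a$.

Replace the kernel $e^{-\kappa|x-x'|}$ by $e^{-\kappa(x-x')}$ when $\kappa<\kappa_1$, and by $0$ when $\kappa\ge\kappa_1$. In both cases the change is at most $e^{-\kappa_1(x-x')}$. Hence

$$Q_a(\mathbf x)=(2\pi)^{1-d}\int_{\kappa<\kappa_1}\frac{m(\theta)}{2\kappa}\,e^{-\kappa x+i\theta\cdot y}\,d\theta+O(e^{-\kappa_1x}),$$

where $m(\theta)=\int e^{\kappa x'}\widehat h(x',\theta)\,dx'$. The function $m$ is real and continuous, depends only on $|\theta|$, and satisfies $m(0)>0$. Polar coordinates give the result with

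$$\mu_a(\kappa)=C_d\,m(\theta)\,(\kappa^2-a)^{\frac{d-3}2},\qquad C_d>0.\qquad∎$$

## 5. The far field of the multi-soliton

Call $h$ a *density* if $h\in L^1(I;Y^s)$ for every $s$. Densities are extended by zero outside $I$. For a family $h(\lambda)$ of functions on $\mathbb R^d$, write

$$[h]_j(t,\mathbf x)=\int_Ie^{-\lambda t}\,h(\lambda)(\mathbf x-c_jt\,\mathbf e_1)\,d\lambda.$$

If $h\in L^1(I;H^s)$ for every $s$, then $[h]_j$ is regular and has rate at least $\lambda_*$.

We also use the free waves

$$e_{k,\eta}(t,\mathbf x)=e^{-kx+i\eta\cdot y-k(|\eta|^2-k^2)t}.$$

For every $c$ they satisfy

$$e_{k,\eta}(t,\mathbf x)=e^{-\ell_c(k,\eta)t}\,e^{-k(x-ct)+i\eta\cdot y}.\tag{5.1}$$

**Direct forcing.** For $j\notin J$, set $g_j^0=0$. For $j\in J$, put $a=c_{j-1}$ and $\kappa=\lambda/(c_j-a)$, and set

$$g_j^0(\lambda)=\frac{\sigma_{j-1}\,\mu_a(\kappa)}{c_j-a}\;V_j\,\psi_{a,\kappa}(\cdot-\mathbf x_{j-1}),\tag{5.2}$$

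with $\mu_a$ extended by zero. This is a density because $\sqrt{c_j}-\kappa_1\ge3\gamma_0$. By Lemma 8, the difference $W_jR_{j-1}-[g_j^0]_j$ has rate at least $\kappa_1(c_j-a)>\lambda_*$. Thus

$$[g_j^0]_j\approx W_jR_{j-1}\qquad(j\in J).\tag{5.3}$$

**Recursive construction.** Soliton $j$ is also forced by the far fields of the slower solitons. For $j=1,\dots,N$ in turn, we define densities $g_j,f_j$ and a function $B_j$ on $(0,\gamma_0)\times\Omega$ such that

$$\int_\Omega\int_0^{\gamma_0}\langle\eta\rangle^s|B_j(k,\eta)|\,dk\,d\eta<\infty\qquad\text{for every }s.\tag{5.4}$$

Given $B_i$ for $i<j$, set for $\lambda\in I$

$$g_{ji}(\lambda)=V_j\int_\Omega B_i(k,\eta)\,e^{-kx+i\eta\cdot y}\,\partial_\lambda k\,d\eta,\qquad k=k_j(\lambda,\eta).$$

For $0\le k\le\gamma_0$ we have $\|V_je^{-kx+i\eta\cdot y}\|_{Y^s}\le C_s\langle\eta\rangle^s$. So (5.4) for $B_i$ shows that $g_{ji}$ is a density. Now define

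$$g_j=g_j^0+\sum_{i<j}g_{ji},\qquad\Phi_j(\lambda)=G_{j,\lambda}\,g_j(\lambda),\qquad f_j=g_j+V_j\Phi_j .$$

By Lemma 6, $\Phi_j\in L^1(I;H^s)$ for every $s$, so $f_j$ is a density. Finally, define the *amplitude*

$$\mathcal A_j(\lambda,\eta)=\widetilde{f_j(\lambda)}\big(k_j(\lambda,\eta),\eta\big)\qquad(\lambda\in I,\ \eta\in\Omega),$$

extend it by zero for $\lambda\notin I$, and set

$$B_j(k,\eta)=-(2\pi)^{1-d}\,k\,\mathcal A_j\big(\ell_{c_j}(k,\eta),\eta\big).\tag{5.5}$$

Estimates (4.2) and (4.3) give (5.4) for $B_j$, which completes the recursion. For almost every $\lambda$, the function $\mathcal A_j(\lambda,\cdot)$ is real-analytic on $\Omega$.

**Proposition 9.** *Let $B=\sum_jB_j$. For every $A>c_N$,*

$$\mathbf 1_{x>At}\,v\approx\mathbf 1_{x>At}\int_\Omega\int_0^{\gamma_0}B(k,\eta)\,e_{k,\eta}\,dk\,d\eta .$$

*Proof.* Set $z_j=[\Phi_j]_j$ and $z=\sum_jz_j$. By (4.1), $\Phi_j=M_{j,\lambda}f_j$. The change of variable $\lambda=\ell_{c_j}(k,\eta)$ and (5.1) give

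$$z_j^{\rm far}:=[M^{\rm far}_{j,\lambda}f_j]_j=\int_\Omega\int_0^{\gamma_0}B_j\,e_{k,\eta}\,dk\,d\eta .$$

By Lemma 7,

$$\|e^{-\gamma_0(x-c_it)}z_i(t)\|+\|\chi(x-c_it)(z_i-z_i^{\rm far})(t)\|\le Ce^{-\lambda_*t}.\tag{5.6}$$

For $i>j$, (3.2) and (5.6) give $W_jz_i\approx0$.

For $i<j$, we have $|W_j|\le Ce^{-\gamma_1(c_j-c_i)t}\chi(x-c_it)$. So (5.6) gives $W_jz_i\approx W_jz_i^{\rm far}$. Now apply (5.1) with $c=c_j$ in the integral for $W_jz_i^{\rm far}$. Wherever $B_i\neq0$ we have $\ell_{c_j}\ge\ell_{c_i}\ge\lambda_*$. The region $\ell_{c_j}\in I$ contributes exactly $[g_{ji}]_j$. The region $\ell_{c_j}>2\lambda_*$ contributes $O(e^{-2\lambda_*t})$ in $L^2$. Hence $W_jz_i\approx[g_{ji}]_j$.

By (4.1),

$$\partial_tz_j+\partial_x(\Delta z_j+W_jz_j)=-\partial_x[g_j]_j.$$

Combining these facts with (5.3), we obtain

$$\mathcal Lz=\partial_x\sum_j\Big(W_j\sum_{i\ne j}z_i-[g_j]_j\Big)\approx-\partial_x\sum_{j\in J}W_jR_{j-1}.$$

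All functions in this formula are regular, so differentiation preserves $\approx$. Proposition 5 gives $\mathcal L(v-z)\approx0$, and Proposition 4 then gives $v\approx z$.

Finally, $\mathbf 1_{x>At}\le e^{-\gamma_1(A-c_i)t}\chi(x-c_it)$. By (5.6), we may replace each $z_i$ by $z_i^{\rm far}$ on $\{x>At\}$. ∎

## 6. The first amplitude does not vanish

**Proposition 10.** *Let $n=\min J$. There is no $\delta>0$ such that $\mathcal A_n(\lambda,\cdot)\equiv0$ on $\Omega$ for almost every $\lambda\in(\lambda_*,\lambda_*+\delta)$.*

*Proof.* Suppose that such a $\delta$ exists. Write $a=c_{n-1}$, $c=c_n$ and $V=V_n$. A translation multiplies the amplitudes by nonzero factors, so we may assume that $\mathbf x_n=0$.

For $0<\kappa<\sqrt a+\gamma_0$, set

$$\lambda=(c-a)\kappa\in(0,2\lambda_*),\qquad\Psi_\kappa=\psi_{a,\kappa}(\cdot-\mathbf x_{n-1}),\qquad Z_\kappa=G_{n,\lambda}(V\Psi_\kappa),$$

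and, for $\eta\in\Omega$,

$$F(\kappa,\eta)=\int V(\Psi_\kappa+Z_\kappa)\,e^{k_n(\lambda,\eta)x-i\eta\cdot y}\,d\mathbf x.$$

**Step 1: continuation in $\kappa$.** For complex $\kappa$,

$$|\psi_{a,\kappa}(\mathbf x)|\le\exp\big(|\operatorname{Re}\kappa|\,|x|+|\operatorname{Re}\sqrt{a-\kappa^2}|\,|y|\big).$$

For real $\kappa$, the squares of the two coefficients sum to $\max(a,\kappa^2)$. Thus $|\psi_{a,\kappa}|\le e^{(\sqrt a+\gamma_0)|\mathbf x|}$ for $\kappa$ in a complex neighborhood of $(0,\sqrt a+\gamma_0)$.

Since $V\le Ce^{-(\sqrt a+4\gamma_0)|\mathbf x|}$, the map $\kappa\mapsto V\Psi_\kappa\in Y^0$ is analytic. By Lemma 6, so is $\kappa\mapsto Z_\kappa\in L^2$. Hence $F(\cdot,\eta)$ is well defined and real-analytic on $(0,\sqrt a+\gamma_0)$.

The recursion gives $g_j=0$ and $B_j=0$ for $j<n$. So $g_n=g_n^0$, and (5.2) yields

$$\mathcal A_n(\lambda,\eta)=\frac{\sigma_{n-1}\,\mu_a(\kappa)}{c-a}\,F(\kappa,\eta)\qquad(\sqrt a<\kappa<\sqrt a+\gamma_0).$$

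As $\mu_a>0$ just to the right of $\sqrt a$, the function $F(\cdot,\eta)$ vanishes on a set of positive measure. Therefore

$$F(\kappa,\eta)=0\qquad\text{for all }\kappa\in(0,\sqrt a+\gamma_0)\text{ and }\eta\in\Omega.\tag{6.1}$$

We will contradict (6.1) for one small value of $\kappa$.

**Step 2: continuation in the transverse frequency.** Let

$$q=(p-1)\sqrt c,\qquad b_0=q-\sqrt a>0.$$

Then $V\le Ce^{-q|\mathbf x|}$. We have $b_0<\sqrt c$ if $p=2$, and $b_0>\sqrt c$ if $p=3$. Fix $\varepsilon>0$ with

$$4\varepsilon<\min\big(\sqrt a,\ b_0,\ |b_0-\sqrt c|\big),$$

and set

$$\mathcal D=\{b\in\mathbb C:|b-\sqrt c|>\varepsilon,\ |b+\sqrt c|>\varepsilon\},\qquad\mathcal D'=\mathcal D\cap\{|\operatorname{Re}b|<b_0-\varepsilon\}.$$

The set $\mathcal D'$ is either a strip, or a strip with two disjoint closed interior discs removed. It is connected and contains the imaginary axis. The real segment $[b_0-2\varepsilon,b_0+\varepsilon]$ lies in $\mathcal D$.

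On $\mathcal D$ we have $|c-b^2|>\varepsilon^2$. If $\lambda<\varepsilon^3/4$, Rouché's theorem shows that

$$k(c-b^2-k^2)=\lambda$$

has exactly one root $k(b)$ in $|k|<\varepsilon/2$. This root is holomorphic in $b\in\mathcal D$, is real for real $b$, and satisfies $|k(b)|\le2\lambda/\varepsilon^2$.

Fix a unit vector $\omega_0\in\mathbb R^{d-1}$. By (4.2), for small $\kappa$,

$$k(-is)=k_n(\lambda,s\omega_0)\qquad\text{for all }s>\eta_0.\tag{6.2}$$

Put $\tau=\sqrt{a-\kappa^2}$ and

$$h(b)=(\operatorname{Re}k(b)-\kappa)^2+(|\operatorname{Re}b|+\tau)^2 .$$

As $\kappa\to0$, we have $\tau\to\sqrt a$, and $k(b)\to0$ uniformly on $\mathcal D$. We now fix $\kappa\in(0,\sqrt a)$ so small that the preceding statements hold and

$$h<q^2\ \text{ on }\mathcal D',\qquad h(b_0+\varepsilon)>q^2.$$

Define

$$\Theta_1(b)=\int V\Psi_\kappa\,e^{k(b)x+b\,\omega_0\cdot y}\,d\mathbf x,\qquad\Theta_2(b)=\int VZ_\kappa\,e^{k(b)x+b\,\omega_0\cdot y}\,d\mathbf x.$$

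Since $0<\Psi_\kappa\le Ce^{-\kappa x+\tau|y|}$, the function $\Theta_1$ is holomorphic on $\{b\in\mathcal D:h(b)<q^2\}$.

Since $Z_\kappa\in L^2$ and $b_0+\frac32\varepsilon<q$, the Cauchy–Schwarz inequality shows that $\Theta_2$ is holomorphic and **bounded** on $\mathcal D\cap\{|\operatorname{Re}b|<b_0+\varepsilon\}$.

By (6.1) and (6.2), $\Theta_1+\Theta_2$ vanishes on a half-line of the imaginary axis. It therefore vanishes on $\mathcal D'$.

Let $b_*$ be the smallest point of $(b_0-2\varepsilon,b_0+\varepsilon)$ where $h=q^2$. The function $\Theta_1+\Theta_2$ is holomorphic near every point of $[b_0-2\varepsilon,b_*)$, and it vanishes near the left endpoint. So it vanishes on this whole segment. Thus $\Theta_1(b)$ stays bounded as $b\uparrow b_*$.

For real $b$, the integrand of $\Theta_1$ is positive. Fatou's lemma gives

$$\int V\Psi_\kappa\,e^{k(b_*)x+b_*\omega_0\cdot y}\,d\mathbf x<\infty.\tag{6.3}$$

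**Step 3: the integral diverges.** We have

$$\Psi_\kappa(\mathbf x)\ge C^{-1}\langle y\rangle^{-\frac{d-2}2}e^{-\kappa x+\tau|y|}.$$

This is immediate for $d=2$. For $d=3$, restrict the integral defining $\psi_{a,\kappa}$ to an arc of length $\langle y\rangle^{-1/2}$ around $y/|y|$.

Since $h(b_*)=q^2$, the vector

$$\boldsymbol\nu=q^{-1}\big(k(b_*)-\kappa,\ (b_*+\tau)\omega_0\big)$$

has length one. By (2.1), the integrand in (6.3) is at least

$$C^{-1}\langle\mathbf x\rangle^{-\frac{(p-1)(d-1)+d-2}2}\,e^{-q(|\mathbf x|-\boldsymbol\nu\cdot\mathbf x)}.$$

Consider the points $\mathbf x=r\boldsymbol\nu+\mathbf x'$ with $r\ge1$, $\mathbf x'\perp\boldsymbol\nu$ and $|\mathbf x'|\le\sqrt r$. On this region $|\mathbf x|-\boldsymbol\nu\cdot\mathbf x\le1/2$, and the cross-section at $r$ has measure comparable to $r^{(d-1)/2}$. So the integral in (6.3) is at least

$$C^{-1}\int_1^\infty r^{\frac{1-(p-1)(d-1)}2}\,dr.$$

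This is infinite because $(p-1)(d-1)\le2$, contradicting (6.3). ∎

## 7. Proof of Theorem 2

We need an elementary fact about Laplace transforms.

**Lemma 11.** *Let $h\in L^1(0,\infty)$ have bounded support, and let $H(t)=\int e^{-\lambda t}h(\lambda)\,d\lambda$. If $e^{rt}H\in L^2(t_0,\infty)$, then $h=0$ almost everywhere on $(0,r)$.*

*Proof.* The function $\mathcal C(\zeta)=\int h(\lambda)(\lambda-\zeta)^{-1}d\lambda$ is holomorphic off $[0,\infty)$. For $\operatorname{Re}\zeta<0$ it equals $\int_0^\infty e^{\zeta t}H(t)\,dt$, which is holomorphic for $\operatorname{Re}\zeta<r$. Hence, for $0<\lambda<r$,

$$\mathcal C(\lambda+i\varepsilon)-\mathcal C(\lambda-i\varepsilon)\to0\qquad\text{as }\varepsilon\downarrow0.$$

This difference is $2\pi i$ times the Poisson integral of $h$, which converges to $h$ in $L^1$. ∎

### Proof of part 2

By part 1, the limit superior is at most $-\lambda_*$. It is nonincreasing in $A$. It therefore suffices to reach a contradiction from

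$$\mathbf 1_{x>At}\,v\approx0\qquad\text{for some }A>c_N.$$

**Step 1: the total amplitude vanishes near the threshold.** Apply Proposition 9, write $x=At+X$, and use (5.1) with $c=A$. Plancherel's theorem in $y$ gives some $\delta\in(0,\lambda_*)$ such that

$$\int_{t_0}^\infty\!\int_0^\infty\!\int_\Omega e^{2(\lambda_*+\delta)t}\,\Big|\int_0^{\gamma_0}B(k,\eta)\,e^{-kX}e^{-\ell_A(k,\eta)t}\,dk\Big|^2d\eta\,dX\,dt<\infty.$$

For almost every $\eta$, the function $B(\cdot,\eta)$ is integrable and the time integral is finite for some $X$. Change variables to $\lambda=\ell_A(k,\eta)$ and apply Lemma 11. We obtain

$$B(k,\eta)=0\quad\text{for almost every }(k,\eta)\text{ with }\ell_A(k,\eta)<\lambda_*+\delta.\tag{7.1}$$

**Step 2: each amplitude vanishes.** We prove, by downward induction on $j=N,\dots,2$, that there is $\delta_j>0$ with

$$\mathcal A_j(\lambda,\cdot)\equiv0\ \text{ on }\Omega\qquad\text{for almost every }\lambda<\lambda_*+\delta_j.\tag{7.2}$$

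Assume (7.2) for all $i>j$. Let $\delta'$ be the minimum of $\delta$ and these $\delta_i$. By (4.2), we can choose an annulus $\Omega'=\{\eta_1<|\eta|<2\eta_1\}$, with $\eta_1>\eta_0$, such that

$$(A-c_j)\,k_j(\lambda,\eta)<\delta'/2\qquad\text{on }I\times\Omega'.$$

Set

$$\delta_j=\min\Big(\frac{\delta'}2,\ (c_j-c_{j-1})\inf_{I\times\Omega'}k_j\Big)>0.$$

Let $\lambda_*<\lambda<\lambda_*+\delta_j$, $\eta\in\Omega'$ and $k=k_j(\lambda,\eta)$. Since $\ell_c(k,\eta)=\lambda+(c-c_j)k$, we have

$$\ell_{c_i}(k,\eta)<\lambda_*\quad(i<j),\qquad\qquad\ell_{c_i}(k,\eta)<\ell_A(k,\eta)<\lambda_*+\delta'\quad(i\ge j).$$

At almost every such point, the terms $B_i$ with $i<j$ vanish by (5.5), because $\ell_{c_i}\notin I$. The terms with $i>j$ vanish by the induction hypothesis. The sum $B$ vanishes by (7.1). Hence $B_j=0$ there.

Thus, for almost every $\lambda\in(\lambda_*,\lambda_*+\delta_j)$, the function $\mathcal A_j(\lambda,\cdot)$ vanishes on $\Omega'$. It is real-analytic on $\Omega$, and $\Omega'$ meets every component of $\Omega$. This proves (7.2).

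For $j=\min J$, (7.2) contradicts Proposition 10. ∎

### Proof of part 3

Let $\varphi(s)=(1+e^{-\gamma s})^{-1}$. Then

$$0<\varphi'\le\gamma\varphi\le\gamma e^{\gamma s},\qquad|\varphi''|\le\gamma\varphi',\qquad|\varphi'''|\le\gamma^2\varphi'.$$

With $\varphi$ evaluated at $x-X(t)$, Kato's identity [9] takes the form

$$\frac d{dt}\int U^2\varphi=-\int\big(3U_x^2+|\nabla_yU|^2+X'U^2\big)\varphi'+\int U^2\varphi'''+\frac{2p}{p+1}\int U^{p+1}\varphi'.\tag{7.3}$$

It follows from (ZK) by integration by parts, since $U(t)\in H^\infty$.

Suppose that $\int e^{\gamma x}U(t_1)^2<\infty$. The solution is bounded in $L^\infty$ on $[t_1,\infty)$. Taking $X$ constant in (7.3) gives

$$\int U(t)^2\varphi(x-X)\le e^{K(t-t_1)}\int U(t_1)^2\varphi(x-X)\qquad(t\ge t_1),$$

with $K$ independent of $X$. Multiply by $e^{\gamma X}$ and let $X\to\infty$. By monotone convergence, $\int e^{\gamma x}U(t)^2\le Ce^{Kt}$. Hence

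$$\|U(t)\|_{L^2(x>At)}^2\le Ce^{(K-\gamma A)t}.$$

For $A$ large enough, both $\mathbf 1_{x>At}U\approx0$ and $\mathbf 1_{x>At}R\approx0$. This contradicts part 2. ∎

## 8. Inelasticity

### Proof of Theorem 1

If $u$ were also an outgoing multi-soliton, it would be global and bounded in $H^1$, and (1.2) would fail for $\beta$ below the smallest outgoing speed. So it suffices to prove (1.2).

Suppose that (1.2) fails for some $\beta>0$. Then $U(t,x,y)=u(-t,-x,y)$ is a global outgoing $N$-soliton, bounded in $H^1$, and

$$\|U(t)\|_{L^2(x>\beta t)}\to0\qquad\text{as }t\to-\infty.\tag{8.1}$$

We show that $U$ decays exponentially on the right. This is the monotonicity argument of Martel and Merle; see [15], and [2, 3] for (ZK).

Fix $\gamma\in(0,1]$ with $\gamma^2\le\beta/4$. For $t\le t_1$ and $x_0>0$, apply (7.3) with

$$X(t)=x_0+\beta t_1+\tfrac\beta2(t-t_1).$$

The quadratic terms on the right of (7.3) are at most

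$$-\int\big(|\nabla U|^2+\tfrac\beta4U^2\big)\varphi'.$$

On a unit cube $\square$, in each of our three cases, the Gagliardo–Nirenberg inequality gives

$$\int_\square|U|^{p+1}\le C\|U\|_{L^2(\square)}^{p-1}\|U\|_{H^1(\square)}^2 .$$

The weight $\varphi'$ varies by a factor of at most $e$ on each cube. Tiling $\{x>\beta t\}$ by unit cubes, we get

$$\int_{x>\beta t}|U|^{p+1}\varphi'\le C\|U\|_{L^2(x>\beta t)}^{p-1}\int(|\nabla U|^2+U^2)\varphi'.$$

By (8.1), we can fix $t_1$, independently of $x_0$, so that this term is absorbed by the quadratic terms for all $t\le t_1$.

On $\{x\le\beta t\}$ we have $\varphi'\le\varphi\le e^{-\gamma x_0}e^{\gamma\beta(t-t_1)/2}$. Since $U$ is bounded in $L^{p+1}$, it follows that

$$\frac d{dt}\int U^2\varphi\le Ce^{-\gamma x_0}e^{\gamma\beta(t-t_1)/2}\qquad(t\le t_1).$$

The same bound on $\varphi$, together with (8.1), shows that $\int U^2\varphi\to0$ as $t\to-\infty$. Integrating in time gives

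$$\int U(t_1)^2\,\varphi(x-x_0-\beta t_1)\,d\mathbf x\le Ce^{-\gamma x_0}.$$

Multiply by $e^{\gamma x_0}$ and let $x_0\to\infty$. We obtain $\int e^{\gamma x}U(t_1)^2<\infty$, which contradicts part 3 of Theorem 2. ∎

### Two nearly equal solitons

Let $p=2$, $c_1=1-\epsilon$ and $c_2=1+\epsilon$, and let $u$ be the incoming 2-soliton. Assume the hypotheses of the main theorem of Pilod and Valet [20]: $\epsilon$ is small, and the transverse offset is at most of order $\epsilon$, as specified there. Their theorem gives, for large positive $t$,

$$u(t)=\sum_{j=1}^2Q_{c_j^+}(\cdot-\mathbf p_j(t))+r(t),$$

where

$$\|r(t)\|_{H^1}+\sum_j|\dot{\mathbf p}_j(t)-c_j^+\mathbf e_1|\le C\epsilon^{3/2},\qquad\|r(t)\|_{H^1(x>t/100)}\to0,$$

$$0\le c_1-c_1^+\le C\epsilon^2,\qquad0\le c_2^+-c_2\le C\epsilon^2 .$$

**Corollary 12.** *In this setting, $\lim_{t\to+\infty}\|r(t)\|_{L^2}$ exists and is positive. Moreover, $c_1^+<c_1$ and $c_2^+>c_2$.*

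*Proof.* Let $E(u)=\int(\frac12|\nabla u|^2-\frac13u^3)$ and $\mathcal M(c)=\|Q_c\|^2$. The function $\mathcal M$ is strictly increasing, and $\frac d{dc}E(Q_c)=-\frac c2\mathcal M'(c)$. Set $D_j=\mathcal M(c_j^+)-\mathcal M(c_j)$.

The two solitons separate, and $r$ tends to zero near each of them. So all cross terms in the mass and energy tend to zero. The conservation laws give

$$m:=\lim_{t\to\infty}\|r(t)\|^2=-D_1-D_2,\qquad e:=\lim_{t\to\infty}E(r(t))=\tfrac12(\bar c_1D_1+\bar c_2D_2),$$

where $\bar c_j$ lies between $c_j$ and $c_j^+$. In particular, $\frac12<\bar c_1<\bar c_2$.

Theorem 1 with $\beta=1/100$ gives $m>0$. Since $r$ is small in $H^1$, we have $\frac13\int|r|^3\le\frac18\|r\|_{H^1}^2$, so $e\ge-m/8$. Therefore

$$(\bar c_2-\bar c_1)D_2=2e+\bar c_1m>0.$$

Thus $D_2>0$ and $D_1=-m-D_2<0$. ∎

## References

1. R. Côte, X. Friederich, *Spatial decay of multi-solitons of the generalized Korteweg–de Vries and nonlinear Schrödinger equations*, arXiv:2203.16919.
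2. R. Côte, C. Muñoz, D. Pilod, G. Simpson, *Asymptotic stability of high-dimensional Zakharov–Kuznetsov solitons*, Arch. Ration. Mech. Anal. 220 (2016).
3. L. G. Farah, J. Holmer, S. Roudenko, K. Yang, *Asymptotic stability of solitary waves of the 3D quadratic Zakharov–Kuznetsov equation*, Amer. J. Math. 145 (2023).
4. A. V. Faminskii, *The Cauchy problem for the Zakharov–Kuznetsov equation*, Differential Equations 31 (1995).
5. X. Friederich, *Non dispersive solutions of the generalized KdV equations are typically multi-solitons*, arXiv:2007.01577.
6. B. Gidas, W.-M. Ni, L. Nirenberg, *Symmetry of positive solutions of nonlinear elliptic equations in $\mathbb R^n$*, Adv. Math. Suppl. Stud. 7A (1981).
7. S. Herr, S. Kinoshita, *Subcritical well-posedness results for the Zakharov–Kuznetsov equation in dimension three and higher*, Ann. Inst. Fourier 73 (2023).
8. H. Iwasaki, S. Toh, T. Kawahara, *Cylindrical quasi-solitons of the Zakharov–Kuznetsov equation*, Physica D 43 (1990).
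9. T. Kato, *On the Cauchy problem for the (generalized) Korteweg–de Vries equation*, Adv. Math. Suppl. Stud. 8 (1983).
10. C. Klein, S. Roudenko, N. Stoilov, *Numerical study of Zakharov–Kuznetsov equations in two dimensions*, J. Nonlinear Sci. 31 (2021); *Numerical study of soliton stability, resolution and interactions in the 3D Zakharov–Kuznetsov equation*, Physica D 423 (2021).
11. M. K. Kwong, *Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$*, Arch. Ration. Mech. Anal. 105 (1989).
12. F. Linares, A. Pastor, *Well-posedness for the two-dimensional modified Zakharov–Kuznetsov equation*, SIAM J. Math. Anal. 41 (2009).
13. Y. Martel, F. Merle, *Description of two soliton collision for the quartic gKdV equation*, Ann. of Math. 174 (2011).
14. Y. Martel, F. Merle, *Inelastic interaction of nearly equal solitons for the quartic gKdV equation*, Invent. Math. 183 (2011).
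15. Y. Martel, F. Merle, *On the nonexistence of pure multi-solitons for the quartic gKdV equation*, Int. Math. Res. Not. (2015); arXiv:1409.7876.
16. Y. Martel, F. Merle, *Inelasticity of soliton collisions for the 5D energy critical wave equation*, Invent. Math. 214 (2018); *Classification of multi-solitons in one sense of time for the 5D energy-critical wave equation*, arXiv:2609.09967.
17. Y. Martel, F. Merle, T. Mizumachi, *Description of the inelastic collision of two solitary waves for the BBM equation*, Arch. Ration. Mech. Anal. 196 (2010).
18. C. Muñoz, *On the inelastic 2-soliton collision for gKdV equations with general nonlinearity*, Int. Math. Res. Not. (2010); arXiv:0903.1240.
19. G. Perelman, *Two soliton collision for nonlinear Schrödinger equations in dimension 1*, Ann. Inst. H. Poincaré Anal. Non Linéaire 28 (2011).
20. D. Pilod, F. Valet, *Dynamics of the collision of two nearly equal solitary waves for the Zakharov–Kuznetsov equation*, arXiv:2403.02262.
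21. F. Valet, *Asymptotic K-soliton-like solutions of the Zakharov–Kuznetsov type equations*, Trans. Amer. Math. Soc. 374 (2021); arXiv:2005.08518.
22. M. I. Weinstein, *Modulational stability of ground states of nonlinear Schrödinger equations*, SIAM J. Math. Anal. 16 (1985).
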